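\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Pm}{\mathbb P}
\newcommand{\Rm}{\mathbb R}
\newcommand{\Sm}{\mathbb S}
\newcommand{\mF}{\mathcal F}
\newcommand{\mG}{\mathcal G}
\newcommand{\mK}{\mathcal K}
\newcommand{\mL}{\mathcal L}
\newcommand{\mN}{\mathcal N}
\newcommand{\mQ}{\mathcal Q}
\newcommand{\sR}{\mathsf R}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\aver}[1]{\langle #1\rangle}
\newcommand{\TP}{|\!|\!|}
\newcommand{\rms}[1]{\TP #1\TP}

\title{Gaussian speckle and ballistic spreading for the paraxial model\\ of wave propagation in a fixed random medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

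\begin{abstract}
We determine the large-distance statistics of a wave beam governed by the paraxial equation in a smooth stationary Gaussian medium with $d\ge2$ transverse dimensions. The medium is fixed: neither a white-noise limit nor a weak-coupling limit is taken. For every incident beam of finite energy, the far field converges as $z\to\infty$ to a circular complex Gaussian speckle field with an explicit covariance. These statistics are displayed by a single realization of the medium. The beam spreads ballistically, and its rescaled intensity converges in probability to a deterministic profile with Fourier transform $(\cosh c|\xi|)^{-d/5}$. The profile depends neither on the incident beam nor on the strength of the disorder. The proof derives a kinetic equation that holds in mean square at every resolution, from that of one scattering event to that of the whole spectrum.
\end{abstract}

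\section{Introduction}
We study a wave beam after a very long journey through one fixed random medium. The model is the paraxial equation
\begin{equation}\label{eq:PWE}
\partial_zu=i\kappa_1\Delta_xu+\frac{i\kappa_2}{\sqrt\theta}\,\nu\Big(\frac z\theta,x\Big)u,\qquad x\in\Rm^d,\qquad u(0,x)=u_0(x),
\end{equation}
where $\nu$ is a stationary Gaussian field and $\kappa_1,\kappa_2,\theta$ are positive constants. None of these constants is assumed small. A dilation in $x$ therefore reduces \eqref{eq:PWE} to
\begin{equation}\label{eq:S}
i\partial_zu=-\tfrac12\Delta_xu+V(z,x)u .
\end{equation}

When $\theta\to0$, \eqref{eq:PWE} turns into the It\^o-Schr\"odinger equation. Bal and Nair \cite{BN3} prove that phase screen (splitting) schemes converge uniformly in $\theta$ on bounded intervals of $z$. They close by pointing to the longer distances at which speckle develops. The main conjecture about that regime is that the field becomes circular complex Gaussian. It has been proved in weak-coupling limits: in Fourier variables in \cite{BKR,GK}, and in physical variables for wide beams in \cite{BN1,BN2}, after the fourth-moment analysis of \cite{GS}. In all these works the medium changes with the distance. Gu and Komorowski \cite{GK} single out the long-time, high-frequency behavior of the Fourier transform as a challenging problem, already for white noise.

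For \eqref{eq:S}, even the width of the beam has been disputed. In white noise the squared width grows like $z^3$ \cite{HKOS}. For a smooth medium and $d\ge2$, Golubovi\'c, Feng and Zeng \cite{GFZ} predicted $z^{9/4}$. Rosenbluth \cite{Ro} predicted $z^2$, with transverse wave numbers of order $z^{1/5}$. His exponents are supported by the analysis and simulations of classical particles in \cite{ADLP}, and the broadening of the spectrum has been observed in optics \cite{LKFS}. Published rigorous results concern other models. They include fast classical particles in non-gradient force fields for $d\ge4$ \cite{DK}, a Markov chain of classical collisions for $d>5$ \cite{SD}, and the growth of Sobolev norms on tori \cite{EKS,HSS}.

We prove the Gaussian conjecture for the far field of \eqref{eq:S} (Theorem~\ref{thm:speckle}). We also prove Rosenbluth's ballistic scaling, in the form of a statistically stable limiting profile (Theorem~\ref{thm:profile}). The mechanism is that the medium accelerates the wave, and a fast wave is weakly scattered. No small parameter is available while the wave is slow. That stage is handled by an ergodic argument.

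Several ideas are borrowed. The limiting Fokker--Planck dynamics and its Bessel structure appear for classical particles in \cite{Ro,ADLP,SD}. We use the Furutsu--Novikov formula \cite{No} and perturbed test functions \cite{FGPS}. Proposition~\ref{prop:escape} adapts the argument of Hopf and Brin from hyperbolic dynamics \cite{Br}. Lemma~\ref{lem:osc} is in the spirit of the operator norm estimates of Black, Drogin and Hern\'andez, see \cite{BDH}. The passage from self-averaging to Gaussianity through a martingale follows \cite{GK}.

Section~\ref{sec:main} states the results. Section~\ref{sec:stab} contains the a priori estimates and Section~\ref{sec:kin} the kinetic equation. The beam profile is obtained in Section~\ref{sec:profile} and the speckle in Section~\ref{sec:speckle}.

\paragraph{Assumptions on the beam and the medium}
Let $d\ge2$ and $u_0\in L^2(\Rm^d)$ with $\|u_0\|=1$. We assume $V=\varphi*W$, where $W$ is white noise on $\Rm^{1+d}$ and $\varphi$ is a real Schwartz function. The power spectrum
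\[
S(\omega,k)=|\hat\varphi(\omega,k)|^2,\qquad \hat\varphi(\omega,k)=\int\varphi(z,x)e^{i\omega z-ik\cdot x}\,dz\,dx,
\]
is assumed \emph{positive everywhere and radial in $k$}. It is then even in $\omega$. Examples are the Gaussian spectrum simulated in \cite{BN3} and the von K\'arm\'an spectrum with Gaussian inner-scale cutoff.

On bounded $z$-intervals, each derivative of $V$ is at most $\aver x$ times a random constant with Gaussian tails. Gr\"onwall's inequality in weighted Sobolev spaces then gives a unitary propagator $U(z,s)$, $z,s\in\Rm$. It preserves the Schwartz class, with seminorms that have all moments. This justifies the differentiations and Gaussian integrations by parts below. Both theorems are stable under $L^2$ approximation of $u_0$, so the proofs assume that $u_0$ is Schwartz.

\paragraph{Notation}
We write $p=-i\nabla_x$, $E=i\partial_z$ and $\Omega(p,k)=k\cdot p+|k|^2/2$. The unitary Fourier transform of a wave $f$ in $x$ is $\hat f$. The inner products of $L^2(\Rm^d)$ and $L^2(\Rm^{1+d})$ are $(\cdot,\cdot)$ and $\aver{\cdot,\cdot}$, antilinear on the left. We set $\rms f_q=(\E\|f\|^q)^{1/q}$ and $\rms f=\rms f_2$. A tilde removes the free motion:
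\[
\tilde f(z)=e^{iz|p|^2/2}f(z),\qquad \tilde V(z)=e^{iz|p|^2/2}V(z)e^{-iz|p|^2/2}.
\]
The noise $W$ up to distance $t$ generates the $\sigma$-field $\mF_t$.

Throughout, $\lambda$ is a large wave number, and
\[
T=\lambda^\eta,\qquad \ell_0=\lambda^{\eta_0},\qquad 0<\eta_0\ll\eta\ll1 .
\]
The exponents $\eta,\eta_0$, and every constant $C$ in an exponent, depend only on $d$. A quantity is \emph{negligible} if it is $O(\lambda^{-N})$ for all $N$, and $\simeq$ denotes equality up to an error that is negligible in $\rms\cdot$. The letter $\psi$ stands for a cutoff $\psi_*(|p|/\lambda)$ with $\psi_*\in C_c^\infty(0,\infty)$. A function of $z$ is \emph{smooth at scale $T$} if its $n$th derivative is $O(T^{-n})$ for all $n$.

\section{Scaling limits and convergence results}\label{sec:main}
\subsection{Limiting coefficients}
Let $q$ range over a hyperplane through the origin of $\Rm^d$. Define
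\begin{equation}\label{eq:coef}
(\Sigma_0,\,D,\,D_\perp)=\int_{\Rm\times\Rm^{d-1}}\Big(1,\frac{\omega^2}2,\frac{q_1^2}2\Big)S(\omega,q)\frac{d\omega\,dq}{(2\pi)^d},
\qquad \gamma=\gamma(\xi)=5|\xi|\Big(\frac{D}{d(d-1)D_\perp}\Big)^{1/2},
\end{equation}
and, for $\xi,v\in\Rm^d$,
\begin{equation}\label{eq:g}
g(\xi,v)=c_D\Big(\frac{\gamma}{\sinh\gamma}\Big)^{d/5}\exp\Big(-\frac{\gamma\coth\gamma}{25D}\,|v|^5\Big).
\end{equation}
The constant $c_D$ makes $g(0,v)=c_De^{-|v|^5/25D}$ a probability density. By scaling, for $b\ge0$,
\begin{equation}\label{eq:laplace}
\int e^{-b|v|^5}g(\xi,v)\,dv=\Big(\cosh\gamma+25Db\,\frac{\sinh\gamma}\gamma\Big)^{-d/5}.
\end{equation}
This is the classical joint Laplace transform of a squared Bessel process of dimension $2d/5$ and its time integral \cite[Chapter XI]{RY}.

\subsection{Main results}
The far field of the beam, which is also the field in the focal plane of a lens, is $\hat u(z,\cdot)$. We observe it near the wave vector $z^{1/5}v$, at resolution $1/z$:
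\[
\mG_z(v,\xi)=z^{d/10}\,\hat u\big(z,\ z^{1/5}v+\xi/z\big).
\]
Let $\mG(v,\cdot)$ be the centered complex Gaussian field with
\[
\E\,\mG(v,\xi)\overline{\mG(v,\xi')}=g(\xi-\xi',v),\qquad \E\,\mG(v,\xi)\mG(v,\xi')=0 .
\]

\begin{theorem}[Gaussian speckle]\label{thm:speckle}
Let $\xi_1,\dots,\xi_n\in\Rm^d$, let $f$ be bounded and continuous on $\mathbb C^n$, and let $B\subset\Rm^d$ be a bounded Borel set. Put $f_z(v)=f(\mG_z(v,\xi_1),\dots,\mG_z(v,\xi_n))$, and define $f_\infty(v)$ in the same way from $\mG$. Then, as $z\to\infty$:
\begin{enumerate}
\item $\displaystyle\int_B|\E f_z(v)-\E f_\infty(v)|\,dv\to0$;
\item $\displaystyle\int_Bf_z(v)\,dv\to\int_B\E f_\infty(v)\,dv$ in probability.
\end{enumerate}
\end{theorem}

In particular, the far-field intensity is asymptotically exponential with mean $g(0,v)$. By the second statement, this law can be read from one speckle pattern.

\begin{theorem}[Ballistic profile]\label{thm:profile}
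For every bounded continuous $G$ on $[0,\infty)$, locally uniformly in $\xi$,
\begin{equation}\label{eq:macro}
\big(u(z),\,e^{i\xi\cdot x/z}\,G(z^{-1/5}|p|)\,u(z)\big)\longrightarrow\int G(|v|)\,g(\xi,v)\,dv\qquad\text{in }L^2(\Pm).
\end{equation}
In particular, $z^d|u(z,zx)|^2dx$ converges weakly, in probability, to the deterministic probability measure with characteristic function $(\cosh\gamma(\xi))^{-d/5}$.
\end{theorem}

\begin{remark}\rm
Multiplying $V$ by a nonzero constant leaves $D/D_\perp$ unchanged, and hence also the profile. For the It\^o-Schr\"odinger equation, and for independent phase screens, the mean spectrum follows a random walk and has width $z^{1/2}$. The width here is $z^{1/5}$. So for no $\theta>0$ do these models approximate \eqref{eq:PWE} uniformly in $z$.
\end{remark}

We end the section with the expansion of the collision operator that produces \eqref{eq:coef}. For a function $\Phi(E,p)$, set
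\[
L\Phi(E,p)=\int S(\Omega,k)\big[\Phi(E+\Omega,p+k)-\Phi(E,p)\big]\frac{dk}{(2\pi)^d},\qquad \Omega=\Omega(p,k).
\]
Collisions preserve $E-|p|^2/2$. On the \emph{shell} $E=|p|^2/2$, and on functions of $p$ alone, $L$ is the usual linear Boltzmann operator.

\begin{lemma}\label{lem:L}
Let $r=|p|\ge1$, $e=p/r$ and $\nabla=(\partial_E,r^{-1}\nabla_{\Sm^{d-1}})$. The total collision rate is $\Sigma_0/r+O(r^{-3})$. For smooth $F(E,e)$,
\[
LF=\frac1r\Big(D\partial_E^2+\frac{D_\perp}{r^2}\Delta_{\Sm^{d-1}}\Big)F+\frac{(d-3)D}{r^3}\partial_EF
+O\Big(\frac{[\nabla^4F]}{r}+\frac{[\nabla^2F]}{r^3}+\frac{[\nabla F]}{r^5}\Big).
\]
Here $[H]=\sup\aver{\rm dist}^{-N}|H|$, where $N$ is arbitrary and ${\rm dist}$ is the distance to $(E,e)$ in the metric $dE^2+r^2de^2$.
\end{lemma}
\begin{proof}
Write $k=k_\parallel e+q$ with $q\perp e$, and take $\omega=\Omega(p,k)$ as a variable. By the decay of $S$, we may assume that $r$ is large and $|\omega|+|k|\le r^{1/4}$. With $a=\omega-|q|^2/2$, we have $r+k_\parallel=(r^2+2a)^{1/2}$ and $dk=d\omega\,dq/(r+k_\parallel)$. Since $S$ is even in $k_\parallel$,
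\begin{equation}\label{eq:weight}
S(\omega,k)\,dk=r^{-1}\Big[S+r^{-2}\big(\tfrac12a^2\partial_\parallel^2S-aS\big)+O(r^{-4})\Big](\omega,q)\,d\omega\,dq ,
\end{equation}
with a rapidly decaying remainder. This gives the total rate.

The exact weight is even in $q$, so we average the increment of $F$ over $\pm q$. The average equals $\omega\partial_EF+O([\nabla^2F])$, up to polynomial factors in $(\omega,q)$. The part of the $r^{-2}$ coefficient in \eqref{eq:weight} that is odd in $\omega$ is $-\omega(\frac12|q|^2\partial_\parallel^2S+S)$. Radial symmetry gives $|q|^2\partial_\parallel^2S=q\cdot\nabla_qS$, so its $q$-integral is $\frac{d-3}2\omega\int S\,dq$. This produces the first-order term.

It remains to integrate against the leading weight $S(\omega,q)/r$. The direction $e$ turns toward $q$ by the angle $\arcsin(|q|(r^2+2\omega)^{-1/2})$. Replacing this angle by $|q|/r$ changes the averaged increment by $O(r^{-2}[\nabla^2F])$. We then expand to fourth order. The terms that are odd in $\omega$ or $q$ vanish, and the quadratic ones give the stated diffusion operator.
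\end{proof}

\section{Stability estimates for the paraxial equation}\label{sec:stab}
\subsection{Covariant operators and loss of memory}
A bounded random operator $B=B(W)$ on $L^2(\Rm^d)$ is \emph{covariant} if translating $W$ in $x$ conjugates $B$ by the same translation. Examples are propagators, Fourier multipliers, and multiplication by bounded fields that are stationary in $x$. Covariance is preserved by products, adjoints, conditioning on $\mF_t$, and conjugation by $e^{ik\cdot x}$. Let $\|B\|$ be the essential supremum of the operator norm. With $\square$ the unit cube, let
\[
\|B\|_\sharp^2=\E\|B1_\square\|_{\rm HS}^2 .
\]

\begin{lemma}\label{lem:trace}
For covariant operators and a field $a(x)$ stationary in $x$,
\begin{gather*}
\|B^*\|_\sharp=\|B\|_\sharp,\qquad \|B_1BB_2\|_\sharp\le\|B_1\|\,\|B\|_\sharp\,\|B_2\|,\\
\|a(x)f(p)\|_\sharp^2=(2\pi)^{-d}\,\E|a(0)|^2\,\|f\|^2,\qquad \rms{Bu_0}\le(2\pi)^{d/2}\|\hat u_0\|_\infty\|B\|_\sharp .
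\end{gather*}
\end{lemma}
\begin{proof}
Covariance gives $\E\|1_\square B1_{\square+j}\|^2_{\rm HS}=\E\|1_{\square-j}B1_\square\|^2_{\rm HS}$. Summing over $j\in\mathbb Z^d$ proves the first identity. The bound for a left factor is clear, and the bound for a right factor follows by taking adjoints. The third formula is read from the kernel. Finally, $\E B^*B$ commutes with translations. It is therefore a nonnegative Fourier multiplier, and its integral is $(2\pi)^d\|B\|_\sharp^2$.
\end{proof}

By truncation and Fatou's lemma, these bounds also apply to factors $a(x)f(p)$ and $f(p)a(x)$ in which $a$ is only square integrable. Call a vector \emph{tame} if it equals $Bu_0$ with $B$ covariant and $\|B\|$ bounded by a power of $\lambda$. We will use two consequences repeatedly. An operator with negligible $\sharp$-norm sends tame vectors to negligible ones. A tame vector that is negligible in $\rms\cdot$ is also negligible in $\rms\cdot_4$. Both facts are uniform in $z$, since $u(z)=U(z,0)u_0$.

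The derivative of $u(z)$ with respect to $W(s,y)$ is $-i\int_0^zU(z,r)\varphi(r-s,\cdot-y)u(r)\,dr$. Its norm in $L^2(dy\,dx)$ is at most $\int_0^z\|\varphi(r-s,\cdot)\|dr$. The Gaussian Poincar\'e inequality therefore gives
\begin{equation}\label{eq:memory}
\rms{u(z)-\E[u(z)|\mF_t]}\le C_N\aver{t-z}^{-N},\qquad t\ge z\ge0 .
\end{equation}
We will also need a summation rule. Suppose that $e_j$ is within $\epsilon_j$, in $\rms\cdot$, of an $\mF_{(j+2)T}$-measurable vector. Orthogonality of martingale differences in each residue class modulo $4$ gives
\begin{equation}\label{eq:sum}
\rms{\textstyle\sum_je_j}\lesssim\Big(\sum_j\rms{e_j}^2\Big)^{1/2}+\sum_j\Big(\rms{\E[e_j|\mF_{(j-2)T}]}+\epsilon_j\Big).
\end{equation}

\subsection{Escape from bounded wave numbers}
\begin{proposition}\label{prop:escape}
As $Z\to\infty$, we have $Z^{-1}\int_0^Z\rms{\aver p^{-1}u(z)}^2dz\to0$.
\end{proposition}
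\begin{proof}
Let $f$ be the indicator function of a ball, and set
\[
A_n^\pm=\frac1n\int_0^nU(0,\pm z)f(p)U(\pm z,0)\,dz .
\]
By Lemma~\ref{lem:trace}, it suffices to show that $\|A_n^+\|_\sharp\to0$.

The map $B(W)\mapsto U(0,1)B(W(\cdot+1))U(1,0)$ is an invertible isometry for $\|\cdot\|_\sharp$. By von Neumann's ergodic theorem, $A_n^+$ and $A_n^-$ converge in this norm to the same limit. They are also contractions. Hence, along a subsequence and for $V$ in a set $\mathcal O$ of full measure, both converge strongly to one operator $A(V)$, and $A(V)1_\square$ is Hilbert--Schmidt.

Let $h(z,x)$ be real, with Fourier transform in $C_c^\infty$. Since $S>0$, it belongs to the Cameron--Martin space of $V$. Thus almost surely $V+\epsilon h\in\mathcal O$ for all rational $\epsilon$. Since $\int\|h(z)\|_\infty dz<\infty$, Duhamel's formula shows that the unitary operators $U_{V+\epsilon h}(0,z)U_V(z,0)$ converge in norm as $z\to\pm\infty$. Their limits are
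\[
P_\pm=1+i\epsilon\int_0^{\pm\infty}U(0,z)h(z)U(z,0)\,dz+O(\epsilon^2).
\]
The two averages give $P_+A(V)P_+^*=A(V+\epsilon h)=P_-A(V)P_-^*$. To first order in $\epsilon$, this says that $A(V)$ commutes with $\int_\Rm U(0,z)h(z)U(z,0)\,dz$.

A countable family of such $h$ is dense in $L^1(\Rm;C_0(\Rm^d))$. So, almost surely, the commutation holds for all $h$ in that space. Letting $h$ concentrate at $z=0$ shows that $A(V)$ commutes with multiplication by every function in $C_0(\Rm^d)$. It is therefore a multiplication operator. Since $A(V)1_\square$ is Hilbert--Schmidt, $A(V)1_\square=0$.
\end{proof}

\subsection{Truncation and oscillation of the medium}
Let $V^\lambda$ be obtained from $V1_{|V|\le\lambda^\eta}$ by a smooth Fourier cutoff in $(z,x)$, equal to one near the origin and dilated to the ball of radius $\ell_0^{1/2}$. Gaussian tails, the decay of $S$ and Bernstein's inequality give
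\begin{equation}\label{eq:trunc}
|\partial^\alpha V^\lambda|\lesssim\lambda^{\eta(1+|\alpha|)},\qquad \E|\partial^\alpha(V-V^\lambda)|^2\ \text{is negligible}.
\end{equation}
Thus $V$ and $V^\lambda$ are interchangeable next to a factor $\psi(p)$, on tame vectors.

The same is true of the propagators. Let $U^\lambda$ be the propagator of $V^\lambda$. Since $[\partial_x^\alpha,V^\lambda]$ has order $|\alpha|-1$, induction shows that $\|\aver p^dU^\lambda(z,s)\aver p^{-d}\|$ is bounded by a power of $\lambda$ for $|z-s|\le T$. Duhamel's formula and Lemma~\ref{lem:trace} then give
\begin{equation}\label{eq:truncU}
\|(U-U^\lambda)(z,s)\aver p^{-d}\|_\sharp\ \text{ and }\ \|\aver p^{-d}(U-U^\lambda)(z,s)\|_\sharp\ \text{ are negligible for }|z-s|\le T .
\end{equation}

\begin{lemma}\label{lem:osc}
Let $V'$ be $V^\lambda$ or one of its first derivatives. Let $|\vartheta|\le1$, and let $I$ be an interval with $|I|\lesssim T$. Then $\int_I\vartheta(s)\psi(p)\tilde V'(s)\,ds=B'+B''$ with $B',B''$ covariant, $\|B'\|\lesssim\lambda^{-1/2+C\eta}|I|^{1/2}$, and $\|B''\|_\sharp$ negligible.
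\end{lemma}
\begin{proof}
By stationarity and conjugation with the free group, assume $0\in I$. By \eqref{eq:trunc}, we may replace $V'$ by the corresponding derivative of $V$. The operator then has the symbol
\[
\beta(x,p)=\psi(p)\int_I\vartheta(s)\,\big(e^{is\Delta/2}V'(s)\big)(x+sp)\,ds
\]
in the quantization that places $p$ on the left. In this quantization, $\|{\rm Op}\,\beta\|_\sharp^2=(2\pi)^{-d}\int\E|\beta(0,p)|^2dp$.

The field $e^{is\Delta/2}V'(s)$ has a covariance $C'(s-s',x-x')$ in the Schwartz class, and $\int|C'(\tau,\tau p)|d\tau\lesssim1/\lambda$ for $|p|\asymp\lambda$. So $\beta$ is Gaussian, with $\E|\partial^\alpha\beta|^2\lesssim T^{2|\alpha|}|I|/\lambda$. Set $\beta$ to zero where it exceeds $\lambda^\eta(|I|/\lambda)^{1/2}$. Then mollify in $(x,p)$ at scale $\lambda^{-2\eta}$, with a Schwartz kernel whose higher moments vanish. Both steps are negligible in the $\sharp$-norm. The Calder\'on--Vaillancourt theorem bounds the operator norm by the supremum of $C$ derivatives of the symbol \cite[Chapter 4]{Zw}. This gives the estimate on $B'$.
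\end{proof}

We record a consequence. Let $f(s)$ be tame on an interval of length $O(T)$ that contains $s_0$ and $I$. Suppose that
\begin{equation}\label{eq:holder}
\rms{f(s)-f(s')}_4\lesssim\lambda^{-1/2+C\eta}|s-s'|^{1/2}m^{1/2}+O(\lambda^{-\infty}).
\end{equation}
Then
\begin{equation}\label{eq:freeze}
\rms{\textstyle\int_I\vartheta\psi\tilde V'(s)\,(f(s)-f(s_0))\,ds}_4\lesssim\lambda^{-3/4+C\eta}m^{1/2}+O(\lambda^{-\infty}).
\end{equation}
Indeed, cut $I$ into pieces of length $\lambda^{-1/2}$ and freeze $f$ on each piece. By \eqref{eq:trunc}, this costs $\lambda^{-3/4+C\eta}m^{1/2}$. By Lemma~\ref{lem:osc}, each of the $O(T\lambda^{1/2})$ pieces then contributes $\lambda^{-5/4+C\eta}m^{1/2}$.

The same two steps apply to $\int_I\vartheta\,(f_1,\psi\tilde V'f_2)\,ds$, when both $f_i$ satisfy \eqref{eq:holder}, $\rms{f_i}_4^2\lesssim m$, and $f_2$ is tame. Both factors can be frozen at $s_0$, at a cost $\lambda^{-3/4+C\eta}m$ in $\rms\cdot$.

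\subsection{Localization in axial and transverse frequency}\label{sec:loc}
The medium can change $|p|^2/2$ by an amount of order $\lambda$, but it changes $E=i\partial_z$ only by an amount of order one. We therefore measure energy with $E$.

A \emph{symbol} is a function $\Phi(E,p)=\int e^{i(\sigma E+y\cdot p)}d\mu(\sigma,y)$ such that
\[
|\Phi|_j:=\int|(\sigma,y)|^j\,d|\mu|\le C_j\lambda^n\quad\text{for all }j,\text{ with $n$ independent of $j$}.
\]
It acts on functions of $(z,x)$ as a superposition of translations. Those longer than $T^{1/2}$ contribute negligibly. Directly from the definition,
\begin{equation}\label{eq:onshell}
\big\|\big(\Phi(E,p)f\big)(z)-\Phi(|p|^2/2,p)f(z)\big\|\le\int\|\tilde f(z-\sigma)-\tilde f(z)\|\,d|\mu| .
\end{equation}
Put $\delta_\pm\Phi=\Phi(E\pm\omega,p\pm k)-\Phi(E,p)$ and $d\mathsf S=(2\pi)^{-d-1}S\,d\omega\,dk$. Then
\begin{equation}\label{eq:Ltau}
L\Phi=\int_\Rm d\tau\int d\mathsf S\ e^{i\tau(\omega-\Omega(p,k))}\,\delta_+\Phi .
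\end{equation}
So $L\Phi$ is a symbol. It changes negligibly if $S$ is smoothly cut off to $|(\omega,k)|\le\ell_0^{1/2}$, and we make this cutoff whenever supports matter.

Let $w=e^{i\zeta\cdot x}$ with $|\zeta|\le1$. For a symbol $F(z,E,p)$ that depends on $z$ with compact support, define
\[
\mQ(F)=\aver{u,wFu}=\int\big(u(z),w\,(F(z,E,p)u)(z)\big)\,dz,\qquad \mN=\big\{|E-|p|^2/2|\le\lambda^{3/2}\big\}.
\]
A \emph{frame} around a set $\mK\subset\{|p|\asymp\lambda\}$ is a triple of real symbols $\chi_0,\chi_1,\chi_2$, supported in $|p|\asymp\lambda$, with $|\chi_i|_0\lesssim1$. We require $\chi_0=1$ within distance $c\ell_0$ of $\mK$, and $\chi_{i+1}=1$ within distance $c\ell_0$ of $\operatorname{supp}\chi_i$. For an interval $J$, the \emph{local mass} is
\[
m=\max_i\ \sup_{\operatorname{dist}(z,J)\le10T}\rms{\chi_iu(z)}_4^2\ \lesssim1 .
\]
We write $u^\chi=\chi_0u$.

Call an operator \emph{narrow} if, up to an error $O(\lambda^{-N})$ for any $N$, it moves the spectrum in $(E,p)$ by $O_N(\ell_0^{1/2})$. Symbols, $V^\lambda$, $w$, and functions of $z$ that are smooth at scale $T$ are narrow. Let $\Phi$ be supported within $O(\ell_0^{1/2})$ of $\mK$. Let $B_1,B_2$ be narrow, with $B_1$ containing a cutoff in $z$. Comparing supports gives
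\begin{equation}\label{eq:local}
\aver{u,B_1\Phi B_2u}\simeq\aver{u^\chi,B_1\Phi B_2u^\chi}.
\end{equation}

\begin{lemma}\label{lem:loc}
\begin{enumerate}
\item[(a)] If a symbol $\Phi$ is supported in $|p|\asymp\lambda$ and vanishes for $|E-|p|^2/2|\le c\lambda^{3/2}$, then $\Phi u(z)\simeq0$. Hence, on the right of \eqref{eq:local}, $\Phi$ may be replaced by any symbol that agrees with it on $\mN$.
\item[(b)] The function $f=\tilde u^\chi$ satisfies \eqref{eq:holder} for $s,s'$ within $5T$ of $J$ and of each other.
\item[(c)] Let $F$ be supported in $J\times\mK$, with $T\le|J|\le\lambda^6$, and let all $(T\partial_z)^nF$ be symbols. Then
\[
\rms{\mQ(F)}\lesssim m|J|\max_{n\le2}\sup_{J\times\mN}|(T\partial_z)^nF|+O(\lambda^{-\infty}).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Put $\mathsf e=E-|p|^2/2$, so that $\mathsf e\,u=Vu$. Choose nested cutoffs $\pi_j=h_j(\mathsf e/\lambda^{3/2})\psi_j(p)$, with $h_j=0$ near zero and $h_j=1$ near infinity, such that $\Phi=\Phi\pi_0$. Multiplication by $V^\lambda$ changes $\mathsf e$ by $O(\lambda\ell_0)$. Hence $\pi_ju\simeq\mathsf e^{-1}\pi_jV^\lambda\pi_{j+1}u$. After the free motion is removed, $\mathsf e^{-1}h_j$ is convolution in $z$ with a kernel of $L^1$ norm $O(\lambda^{-3/2})$. Each step therefore gains $\lambda^{\eta-3/2}$, and we iterate.

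(b) We have $\mathsf e\chi_iu\simeq\chi_iV^\lambda\chi_{i+1}u$ for $i=0,1$. Let $f_1=(\chi_1u)^\sim$. The case $i=0$ expresses $f(s)-f(s')$ as a bounded superposition of unitary images of integrals $\int_a^b\psi\tilde V^\lambda f_1\,dr$, with $b-a=|s-s'|$. The case $i=1$ gives $f_1(r)\simeq f_1(a)+\int_a^rf_2$, with $f_2$ tame and $\rms{f_2}_4\lesssim\lambda^\eta m^{1/2}+O(\lambda^{-\infty})$. Thus
\[
\int_a^b\psi\tilde V^\lambda f_1\,dr\simeq\Big(\int_a^b\psi\tilde V^\lambda\Big)f_1(a)+\int_a^b\Big(\int_r^b\psi\tilde V^\lambda\Big)f_2(r)\,dr ,
\]
and Lemma~\ref{lem:osc} applies.

(c) Use a partition of unity in $z$ at scale $T$, and a Fourier series on each piece. This reduces the claim to $F=\vartheta(z)\Phi(E,p)$. By \eqref{eq:local} and (a), replace $u$ by $u^\chi$ and cut $\Phi$ off to $\mN$. We may also restrict $u^\chi$ to a $T$-neighborhood of $\operatorname{supp}\vartheta$. Plancherel's theorem in $(z,x)$ concludes the proof.
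\end{proof}

\section{Error estimates for the kinetic equation}\label{sec:kin}
Let $1\le\ell\lesssim\lambda^2$. A symbol supported in $|p|\asymp\lambda$ has \emph{type $\ell$} if it agrees on $\mN$ with a symbol $\Phi_0$ such that
\begin{equation}\label{eq:type}
|\Phi_0|_1\lesssim\ell^{-1},\qquad |\Phi_0|_2\lesssim\ell^{-2}+(\lambda\ell)^{-1}.
\end{equation}
Collisions occur at rate $1/\lambda$, so the natural distance for such a symbol is $\lambda\ell^2$. Set
\[
\mL=\partial_z+i\Omega(p,\zeta)+L .
\]

\begin{proposition}\label{prop:kin}
Let $F(z,E,p)$ be supported in $J\times\mK$, with $J\subset[10T,\infty)$ and $|J|\ge T$. Suppose that each $(T\partial_z)^nF$ has type $\ell$, uniformly in $z$. Then
\[
\rms{\mQ(\mL F)}\lesssim\big(mT^{-1/4}+O(\lambda^{-\infty})\big)\Big(1+\frac{|J|}{\lambda\ell^2}\Big)+m\,|J|\,|\zeta|\,\frac{\lambda^{3/2}}\ell .
\]
\end{proposition}

The important feature is that the error is proportional to the local mass. We first treat one block. Let $F=\vartheta(z)\Phi(E,p)$, where $\Phi$ has type $\ell$ and $\vartheta$ is smooth at scale $T$ and supported in $|z-jT|\le T$. Differentiating $(u,wFu)$ in $z$ and using \eqref{eq:S} gives
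\begin{equation}\label{eq:ej}
e_j:=-\mQ(\mL F)=\aver{u,w\vartheta\,(i[V,\Phi]-L\Phi)\,u}.
\end{equation}
Negligible terms are omitted from the next two lemmas.

\subsection{Conditional mean of a block}
Define the self-energy $\Sigma(p)=\int_0^\infty d\tau\int d\mathsf S\,e^{i\tau(\omega-\Omega(p,k))}$. It is $O(1/|p|)$, and $2\operatorname{Re}\Sigma$ is the total collision rate.

\begin{lemma}\label{lem:mean}
We have
\[
\rms{\E[e_j|\mF_{(j-2)T}]}\lesssim mT\lambda^{C\eta}\Big(\frac1{\lambda^4\ell}+\frac1{\lambda^3\ell^2}+\frac{|\zeta|}\ell\Big).
\]
Moreover, for $z\ge T$,
\begin{equation}\label{eq:selfenergy}
\rms{\E[\psi(p)(\Sigma(p)-iV(z))u(z)\,|\,\mF_{z-T/2}]}\lesssim\lambda^{-3+C\eta}.
\end{equation}
\end{lemma}
\begin{proof}
\emph{Integration by parts.} A variation $h$ of the potential changes $u(z)$ by $-i\int_0^zU(z,s)h(s)U(s,z)\,ds\,u(z)$. Define the $z$-dependent unitary operator $\sR=\sR(\tau,k)$ by
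\[
e^{-ik\cdot x}U(z,z-\tau)\,e^{ik\cdot x}\,U(z-\tau,z)=e^{-i\tau\Omega(p,k)}\,\sR .
\]
The noise before $(j-2)T$ contributes negligibly to the explicit factor $V$ in \eqref{eq:ej}, and to its covariance with the potential. We integrate by parts in the later noise, and expand the covariance in plane waves $h=e^{i(k\cdot x-\omega z)}$. We have $[\bar h,\Phi]=\delta_+\Phi\,\bar h=-\bar h\,\delta_-\Phi$. It follows that $\aver{u,w\vartheta\,i[V,\Phi]u}$ has the same conditional mean, up to a negligible error, as
\begin{equation}\label{eq:novikov}
\int_0^Td\tau\int d\mathsf S\ \big\langle u,\ \vartheta\big(w\,\delta_+\Phi\,e^{i\tau(\omega-\Omega)}\sR+\sR^*e^{-i\tau(\omega-\Omega)}w\,\delta_+\Phi\big)u\big\rangle .
\end{equation}
The first term comes from the right factor $u$. The second comes from the left factor, after the change $(\omega,k)\to(-\omega,-k)$. The range $\tau>T$ was dropped because the $\omega$-integral decays rapidly in $\tau$. We cut off $S$ as in Section~\ref{sec:loc}. Each $\sR$ then stands next to a factor supported in $|p|\asymp\lambda$. By \eqref{eq:truncU}, we may construct $\sR$ from $V^\lambda$.

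\emph{Reduction to short intervals.} By Galilean invariance, $\sR=U^\lambda_k(z,s)U^\lambda(s,z)$, where $s=z-\tau$ and $U_k^\lambda$ is the propagator of the potential $V^\lambda(r,x+(r-s)k)$. Duhamel's formula gives $\|\partial_k^\alpha\sR\|\lesssim\lambda^{4\eta|\alpha|}$ for $\tau\le T$. Integrate by parts in $k$, using
\[
e^{-i\tau k\cdot p}=i\tau^{-1}|p|^{-2}\,p\cdot\nabla_k\,e^{-i\tau k\cdot p}.
\]
This is legitimate because, in each term, all multipliers are on one side of $\sR$. Each step gains $\lambda^{4\eta}/(\tau\lambda)$. Hence only $\tau\le\tau_1:=\lambda^{-1+5\eta}$ matters. The same holds for $|\tau|$ in \eqref{eq:Ltau}.

\emph{Expansion.} For $\tau\le\tau_1$, the $n$th term of the Dyson series of $\sR$ is $O((\tau\lambda^\eta)^n)$, so $\sR$ is narrow. By \eqref{eq:local} and Lemma~\ref{lem:loc}(a), we replace $u$ by $u^\chi$ and $\Phi$ by $\Phi_0$. We now ignore factors $\lambda^{C\eta}$. An operator of size $\epsilon$ in the integrand then contributes $mT\epsilon/\lambda$.

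Duhamel's formula for $U^\lambda_k-U^\lambda$ and Taylor's formula give $\sR=1+\sR_1+O(\lambda^{-3})$, where
\[
\sR_1=-i\int_0^\tau(\tau-\rho)\,e^{-i\rho|p|^2/2}\,k\cdot\nabla_xV^\lambda(z,x)\,e^{i\rho|p|^2/2}\,d\rho=O(\lambda^{-2}).
\]
The remainder has size $\lambda^{-3}/\ell$ in the integrand. Moving $w$ to the left in the second term of \eqref{eq:novikov} shifts $p$ by $\zeta$. This costs $(\lambda^{-3}+|\zeta|/\lambda)/\ell$. By \eqref{eq:Ltau}, the terms with $\sR=1$ then add up to $L\Phi$.

For the terms in $\sR_1$, observe that $\sR_1(\tau,-k)^*=\sR_1(\tau,k)$. Reverse the signs of $(\omega,k)$ in the second term. Up to $O(\lambda^{-3}/\ell)$, the sum of the two terms becomes $e^{i\tau\omega}$ times
\[
\big[\delta_+\Phi_0\,e^{-i\tau k\cdot p},\,\sR_1\big]+\sR_1e^{-i\tau k\cdot p}\,(\delta_+\Phi_0+\delta_-\Phi_0).
\]
The second difference is $O(|\Phi_0|_2)$. The commutator of $\sR_1$ with a translation by $Y$ is $O(\lambda^{-2}|Y|)$. So the whole expression is $O(\lambda^{-2}|\Phi_0|_2+\lambda^{-3}|\Phi_0|_1)$. With \eqref{eq:type}, this proves the first claim.

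For \eqref{eq:selfenergy}, the same integration by parts replaces $-i\psi Vu$ by $-\int_0^{\tau_1}d\tau\int d\mathsf S\,\psi\,e^{i\tau(\omega-\Omega)}\sR u$. It remains to use $\sR=1+O(\lambda^{-2+C\eta})$.
\end{proof}

\subsection{Fluctuations of a block}
Over a distance $T$, the natural size of the fluctuations is $(T/\lambda)^{1/2}m/\ell$. Transverse dispersion improves on it when $d\ge2$.

\begin{lemma}\label{lem:var}
We have $\rms{e_j}\lesssim m\,\ell^{-1}\big(\lambda^{-1/2}T^{1/4}+\lambda^{1+C\eta}|\zeta|\big)$.
\end{lemma}
\begin{proof}
In \eqref{eq:ej}, replace $V,u,\Phi$ by $V^\lambda,u^\chi,\Phi_0$. Since only $|\tau|\le\tau_1$ matters in \eqref{eq:Ltau}, the term $L\Phi$ contributes $m\lambda^{-1+C\eta}/\ell$.

Write $\Phi_0$ as a superposition of translations, and each resulting difference of $V^\lambda$ as an integral of its gradient. The commutator term becomes a superposition, of total weight $O(1/\ell)$, of integrals
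\[
I=\int\vartheta(s+\sigma)\,\big(f_1(s),\psi\tilde V'(s)f_2(s)\big)\,ds .
\]
Here $|\sigma|\le T^{1/2}$, and each $f_i(s)$ is a fixed unitary image of $\tilde u^\chi(s+\sigma_i)$ with $|\sigma_i|\lesssim T^{1/2}$. To obtain this form we froze $e^{is|p|^2/2}we^{-is|p|^2/2}=we^{is\Omega(p,\zeta)}$ on the block. This costs $m\lambda^{1+C\eta}|\zeta|$.

By Lemma~\ref{lem:loc}(b) and the bilinear form of \eqref{eq:freeze}, we freeze $f_1,f_2$ at $s_0=(j-3)T$, at a cost $m\lambda^{-3/4+C\eta}$. By \eqref{eq:memory}, we may replace them by their conditional means given $\mF_{(j-2)T}$. We may then replace $V'$ by the corresponding derivative of the part of $V$ generated by the later noise. Conditionally, $I$ is now a centered Gaussian variable. Up to a negligible error, its variance is bounded by
\[
\int dk\,dp\,dp'\ \big|\hat f_1(p+k)\hat f_2(p)\hat f_1(p'+k)\hat f_2(p')\big|\int\aver{(\omega,k)}^2S(\omega,k)\,|\hat\vartheta(\Omega-\omega)\hat\vartheta(\Omega'-\omega)|\,d\omega ,
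\]
where $\Omega=\Omega(p,k)$ and $\Omega'=\Omega(p',k)$. Since $|\hat\vartheta(\omega)|\lesssim T\aver{T\omega}^{-N}$, the $\omega$-integral is at most a constant times
\[
T\,\aver k^{-N}\aver{k\cdot p}^{-2}\aver{k\cdot p'}^{-2}\aver{Tk\cdot(p-p')}^{-2}.
\]
Bound the product of the four factors by $|\hat f_2(p)|^2|\hat f_1(p'+k)|^2$ plus the symmetric term. Use $p'+k$ as a new variable. The variance is then at most a constant times
\[
T\|f_1\|^2\|f_2\|^2\sup_{|p|\asymp\lambda,\ a\in\Rm^d}\int\aver k^{-N}\aver{k\cdot p}^{-2}\big\langle T(|k|^2+a\cdot k)\big\rangle^{-2}dk .
\]
Choose the $k_1$-axis along $p$. Since $\sup_c\int\aver{T(t^2-c)}^{-2}dt\lesssim T^{-1/2}$, the $k_2$-integral gives $T^{-1/2}$. The $k_1$-integral then gives $1/\lambda$. Hence $\rms I^2\lesssim m^2T^{1/2}/\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kin}]
Split $F$ into blocks with a partition of unity at scale $T$. A Fourier series in $z$ writes each block as a rapidly convergent sum of products $\vartheta(z)\Phi(E,p)$. So both lemmas hold for each block. By its definition in \eqref{eq:ej} and by \eqref{eq:memory}, $e_j$ is negligibly close to an $\mF_{(j+2)T}$-measurable variable. Apply \eqref{eq:sum} to the $O(|J|/T)$ blocks. Apart from the terms in $\zeta$, the fluctuations contribute $mT^{-1/4}(|J|/\lambda\ell^2)^{1/2}$. Since $\ell\lesssim\lambda^2$, the conditional means contribute $m\lambda^{-1+C\eta}|J|/\lambda\ell^2$. The terms in $\zeta$ total at most $m|J||\zeta|\lambda^{1+C\eta}/\ell$.
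\end{proof}

\section{Convergence results for the beam profile}\label{sec:profile}
Our aim here is Theorem~\ref{thm:profile}. Let $Z$ be the final distance and $\zeta=\xi/Z$, with $\xi$ bounded. For a function $\Phi_z(p)$, set
\begin{equation}\label{eq:defect}
\mathcal E(\Phi)=\Big[(u,w\Phi_zu)\Big]_{z=0}^{z=Z}-\int_0^Z(u,w\,\mL\Phi_z\,u)\,dz=\int_0^Z\big(u,w(i[V,\Phi_z]-L\Phi_z)u\big)\,dz .
\end{equation}
This vanishes when $\Phi$ does not depend on $p$.

\subsection{Estimate on a dyadic annulus}
\begin{lemma}\label{lem:dyadic}
Let $\Phi_z=G_z(|p|^2/2)+\lambda^{-1}\Psi_z(p)$. Suppose that $G_z(|p|^2/2)$ and $\Psi_z(p)$ are supported in $|p|\asymp\lambda$ and have bounded derivatives of all orders in $(z/Z,p/\lambda)$. Then, for all large $\lambda$ and all $Z\ge1$,
\[
\rms{\mathcal E(\Phi)}\lesssim\lambda^{-\eta/4}\,(1+Z/\lambda^5).
\]
\end{lemma}
\begin{proof}
By \eqref{eq:trunc}, the last integrand in \eqref{eq:defect} is $O(\lambda^{-1+C\eta})$ in $\rms\cdot$. This settles the case $Z\lesssim T$. Otherwise, it lets us replace $1_{[0,Z]}$ by a cutoff $\vartheta$ that is smooth at scale $T$, is supported in $[10T,Z]$, and has $\int|\vartheta'|\le2$. We must then bound $\int(u,w\mL(\vartheta\Phi)u)\,dz$.

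The symbol $F=\vartheta\,(\psi(p)G_z(E)+\lambda^{-1}\Psi_z(p))$ has type $\lambda^2$, provided $\psi=1$ on a wide enough annulus. Proposition~\ref{prop:kin}, with $m\lesssim1$, gives the stated bound for $\mQ(\mL F)$. On the shell, $\mL F=\mL(\vartheta\Phi)$. It remains to estimate the cost of setting $E=|p|^2/2$.

Write $G_z(E)=\int e^{i\sigma E}d\mu(\sigma)$, so that $\int|\sigma|^jd|\mu|\lesssim\lambda^{-2j}$. By \eqref{eq:trunc}, $\rms{\psi(\tilde u(z-\sigma)-\tilde u(z))}\lesssim|\sigma|\lambda^\eta$. As in \eqref{eq:onshell}, the terms $\partial_z$ and $i\Omega(p,\zeta)$ of $\mL$ cost $\lambda^{\eta-2}(1+Z|\zeta|\lambda)\lesssim\lambda^{\eta-1}$ in total. For the collision term, Lemma~\ref{lem:loc}(a) replaces $L(\psi G)$ by $\psi LG$. Lemma~\ref{lem:L} gives $Le^{i\sigma E}=b(\sigma,p)e^{i\sigma E}$ with $|b|\lesssim\sigma^2/\lambda+|\sigma|/\lambda^3$. So this term costs $Z\lambda^{\eta-7}$.
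\end{proof}

\subsection{Proof of Theorem~\ref{thm:profile}}
Fix $b>0$ and a large $R$. Let $y=|p|^5\chi(|p|/R)$, where $\chi$ is smooth, vanishes on $[0,1]$, and equals one on $[2,\infty)$. Put
\[
\phi(t)=\cosh\gamma t+25Db\,\frac{\sinh\gamma t}{\gamma},\qquad
F_z=\phi(t)^{-d/5}\exp\Big(-\frac{\phi'(t)}{25D\,\phi(t)}\,\frac yZ\Big),\qquad t=1-\frac zZ .
\]
From $\phi''=\gamma^2\phi$ we obtain
\begin{equation}\label{eq:riccati}
\partial_zF+D(25y\,\partial_y^2+5d\,\partial_y)F=\frac{|\xi|^2\,yF}{d(d-1)D_\perp Z^2}.
\end{equation}
With $e=p/|p|$, define the test function $\Phi=F(1+ih_1+h_2)$, where
\begin{equation}\label{eq:correctors}
h_1=\frac{y\,(\xi\cdot e)}{(d-1)D_\perp Z|p|},\qquad h_2=-\frac{y|p|^3\big((\xi\cdot e)^2-|\xi|^2/d\big)}{2d(d-1)D_\perp^2Z^2}.
\end{equation}
Say that a function has order $n$ if its derivatives $\partial_p^\alpha$ are $O(\aver p^{n-|\alpha|})$. The ratio $\phi'/\phi$ is bounded below on $[0,1]$. So, uniformly in $Z\ge R^5$, the functions $Z(F-\phi^{-d/5})$, $ZFh_1$ and $ZFh_2$ have orders $5$, $4$ and $3$.

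The angular factors in \eqref{eq:correctors} are spherical harmonics with eigenvalues $-(d-1)$ and $-2d$. Lemma~\ref{lem:L} on the shell therefore gives, with errors $O_R(Z^{-1}\aver p^{-1})$,
\begin{gather*}
LF=D(25y\,\partial_y^2+5d\,\partial_y)F,\qquad L(Fh_1)=-\frac{\xi\cdot p}ZF,\\
L(Fh_2)-\frac{\xi\cdot p}ZFh_1=-\frac{|\xi|^2\,yF}{d(d-1)D_\perp Z^2}.
\end{gather*}
The remaining terms of $\mL\Phi$ are $\partial_z(Fh_1)$, $\partial_z(Fh_2)$, $(\zeta\cdot p)Fh_2$ and $|\zeta|^2\Phi$. They obey the same bound, because $F$ decays exponentially in $y/Z$. With \eqref{eq:riccati}, we conclude that $|\mL\Phi|\le C_RZ^{-1}\aver p^{-1}$. By Proposition~\ref{prop:escape}, $\int_0^Z(u,w\mL\Phi\,u)\,dz\to0$ in $L^2(\Pm)$.

Next, split $\Phi-\phi^{-d/5}$ into dyadic pieces with $\lambda\gtrsim R$. Each piece is $\min(1,\lambda^5/Z)$ times a function as in Lemma~\ref{lem:dyadic}, uniformly in $R$. Hence
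\[
\rms{\mathcal E(\Phi)}\lesssim\sum_{\lambda\gtrsim R}\lambda^{-\eta/4}\lesssim R^{-\eta/4}.
\]
At $z=0$ we have $(u_0,w\Phi_0u_0)\to\phi(1)^{-d/5}$. At $z=Z$ we have $\Phi_Z-e^{-b|p|^5/Z}\to0$ uniformly in $p$. Let $Z\to\infty$ and then $R\to\infty$. By \eqref{eq:laplace}, this proves \eqref{eq:macro} for $G(r)=e^{-br^5}$, locally uniformly in $\xi$. The span of these functions is dense in $C_0[0,\infty)$. The case $\xi=0$ shows that no mass is lost at infinity, so \eqref{eq:macro} holds for every bounded continuous $G$. Taking $G=1$ gives the profile.\qed

\section{Convergence results for the speckle field}\label{sec:speckle}
In this section $\lambda=Z^{1/5}$ and $\zeta=\xi/Z$.

\subsection{Self-averaging at the scale of one collision}
\begin{proposition}\label{prop:local}
Fix $v\ne0$, $\xi\in\Rm^d$, $K>0$ and a Schwartz function $A$ on $\Rm^{1+d}$. Let $p_0=\lambda v$, $E_0=|p_0|^2/2$ and $u^A=A(E-E_0,p-p_0)u$. Uniformly for $|z-Z|\le K\lambda$,
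\[
\lambda^{d+1}|v|\,\big(u^A(z),e^{i\xi\cdot x/Z}u^A(z)\big)\longrightarrow g(\xi,v)\int_{\Rm\times v^\perp}|A(\omega,q)|^2\,d\omega\,dq\qquad\text{in }L^2(\Pm),
\]
and $\rms{\tilde u^A(z)-\tilde u^A(z')}_4^2=o(\lambda^{-d-1})$ for $|z-z'|\le T$.
\end{proposition}

\begin{proof}
\emph{Cells.} Fix a large $R$, and the window $(1/2,2)\times(1/R,R)$ for the variables $(z/Z,E/\lambda^2)$. A \emph{cell} consists of a point $(z_0,E_0)$ in this window, a direction $e_0$, and a scale $\ell_0\le\ell\le c\lambda^2$. In Steps 1 and 2, $E_0$ is arbitrary. Put $r_0=\sqrt{2E_0}$, and give $M=\Rm\times\Sm^{d-1}$ the metric $dE^2+r_0^2de^2$. Balls of radius $\ell$ have volume comparable to
\[
\vol(\ell)=\ell\min(\ell,\lambda)^{d-1}.
\]

A \emph{bump} at scale $\ell$ is a function $F$ on $M$, supported in a ball of radius $O(\ell)$, with $|\nabla^nF|\lesssim\ell^{-n}$ for all $n$. We identify it with the symbol $\psi(p)F(E,p/|p|)$, where $\psi=1$ on a wide annulus. By Lemma~\ref{lem:loc}(a), the choice of $\psi$ is immaterial. This symbol has $|\cdot|_0\lesssim1$ and has type $\ell$. Indeed, for $\ell\le\lambda$ it is a smooth function adapted to a box with $d$ sides $\ell$ and one side $\lambda$. For $\ell>\lambda$, the spherical mean of $F$ depends only on $E$, and the remainder has amplitude $O(\lambda/\ell)$. Bumps at scale $\ell$ also provide a frame around its support.

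For each cell, choose a real bump $\chi$ equal to one on the ball of radius $\ell$ around $(E_0,e_0)$. Define the density of the cell by
\begin{equation}\label{eq:density}
\rho=\lambda^{d+1}\vol(\ell)^{-1}\rms{\chi u(z_0)}_4^2\ \lesssim\ \lambda^{d+1}/\vol(\ell).
\end{equation}
Every bump is its own product with such a $\chi$ at a comparable scale. So the local mass of a frame at scale $\ell$ is at most a constant times $\lambda^{-d-1}\vol(\ell)$ times one plus the largest density of the neighboring cells.

\emph{Step 1: comparison with a macroscopic scale.} Let $\mathsf d$ be the distance from $(z_0/Z,E_0/\lambda^2)$ to the boundary of the window. Fix a small $\epsilon>0$, and put
\[
\ell_1=\epsilon\,\mathsf d\,\lambda^2,\qquad z_1=z_0-r_0\ell_1^2,\qquad \Delta_*=D\partial_E^2+D_\perp r_0^{-2}\Delta_{\Sm^{d-1}} .
\]
Assume $\mathsf d\ge\lambda^{-1/2}$ and $\ell\le\ell_1$. Let $\rho^*$ be one plus the largest density among the cells at distance at least $\mathsf d/2$ from the boundary. Let $\pi(E)$ be a smooth cutoff to $|E-E_0|\lesssim\ell_1/\sqrt\epsilon$. For $i=0,1$, let $\varrho_i(z)=T^{-1}\varrho((z-z_i)/T)$, where $\varrho$ is a smooth probability density supported in $[-1,0]$. We claim that every bump $F$ at scale $\ell$ around $(E_0,e_0)$ satisfies
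\begin{equation}\label{eq:compare}
\rms{\mQ(\varrho_0F)-\mQ(\varrho_1\pi\,e^{\ell_1^2\Delta_*}F)}\lesssim(\epsilon+o(1))\,\rho^*\lambda^{-d-1}\vol(\ell),
\end{equation}
with a constant independent of $\epsilon$.

To prove it, let $F_z=e^{(z_0-z)\Delta_*/r_0}F$ and $l^2=\ell^2+(z_0-z)/r_0$. The Gaussian bounds for the heat kernels of the line and the sphere, and for their derivatives, give
\begin{equation}\label{eq:heat}
|\nabla^nF_z|\lesssim l^{-n}H,\qquad H=\frac{\vol(\ell)}{\vol(l)}\Big\langle\frac{\operatorname{dist}(\cdot,(E_0,e_0))}{l}\Big\rangle^{-N}.
\end{equation}
Take the test function
\[
\Phi=\vartheta(z)\,\pi(E)\,(1+ih_1(p))\,F_z,\qquad \vartheta'=\varrho_1-\varrho_0 .
\]
Here $\vartheta$ has compact support, and $h_1=O(1/\lambda)$ is the corrector \eqref{eq:correctors} with $y=|p|^5$. Multiplication by $1+ih_1$ preserves the type of a bump.

Split $\Phi$ by a smooth partition of unity, first into dyadic ranges of $l$ and then into balls of radius $l$. Each piece lives on a $z$-interval of length $O(\lambda l^2)$ and is a multiple of a symbol of type $l$. By \eqref{eq:heat}, the coefficients in one dyadic range sum to $O(\vol(\ell)/\vol(l))$. Proposition~\ref{prop:kin} gives
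\[
\rms{\mQ(\mL\Phi)}\lesssim T^{-1/4}(\log\lambda)\,\rho^*\lambda^{-d-1}\vol(\ell).
\]

We now compute $\mL\Phi$ on $\mN$. There, $|p|/r_0=1+O(\lambda^{-1/2}+|E-E_0|/\lambda^2)$. Lemma~\ref{lem:L} gives $Lh_1=-\zeta\cdot p+O(\lambda^{-6})$. Since $\nabla_ph_1=O(\lambda^{-2})$, we also have
\[
L(h_1F_z)=F_zLh_1+h_1LF_z+O(\lambda^{-3}l^{-1}H).
\]
Finally, $\Omega(p,\zeta)h_1=O(\lambda^{-5})$. Applying Lemma~\ref{lem:L} to $F_z$, we obtain
\[
\big|\mL\big((1+ih_1)F_z\big)\big|\lesssim\frac{H}{\lambda l^2}\Big(\frac1{l^2}+\frac l{\lambda^2}+\frac1{\lambda^{1/2}}\Big),
\]
and the same bound holds for the derivatives $(T\partial_z)^n$. We estimate this residual by Lemma~\ref{lem:loc}(c) on the same pieces. Over the dyadic $l\in[\ell,2\ell_1]$, the terms in the bracket sum to $O(\epsilon)+o(1)$. By \eqref{eq:heat}, the region where $\pi$ varies contributes $O(\epsilon)$ as well. What remains is the term containing $\vartheta'$. In it, we drop $h_1$ and freeze $F_z$, with relative error $O(T/\lambda)$. This proves \eqref{eq:compare}.

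\emph{Step 2: the densities are bounded.} Apply \eqref{eq:compare} with $\xi=0$ and $F=\chi^2$. Commuting $\chi$ with $\varrho_0$ costs $m/T$. So, by Lemma~\ref{lem:loc}(b),
\begin{equation}\label{eq:pointwise}
\rms{\mQ(\varrho_0\chi^2)-\|\chi u(z_0)\|^2}\lesssim m/T+O(\lambda^{-\infty}).
\end{equation}
By Lemma~\ref{lem:loc}(c) with $m\lesssim1$, the second term in \eqref{eq:compare} is $O(\vol(\ell)/\vol(\ell_1))$. Therefore
\[
\rho\lesssim(\epsilon\,\mathsf d)^{-1}+(\epsilon+o(1))\,\rho^*.
\]
By \eqref{eq:density}, this also holds when $\ell>\ell_1$. Let $\bar\rho$ be the supremum of $\mathsf d^{2d+2}\rho$ over all cells. It is finite by \eqref{eq:density}, which also shows that the cells with $\mathsf d\le\lambda^{-1/2}$ contribute $O(1)$. Hence $\bar\rho\lesssim\epsilon^{-1}+(\epsilon+o(1))\bar\rho$. Taking $\epsilon$ small gives $\bar\rho\lesssim1$.

\emph{Step 3: identification at scale $\ell_0$.} Choose $R$ so that $1/R<|v|^2/2<R$. Let $F$ be a bump at scale $\ell_0$, with $z_0/Z\to1$ and $r_0/\lambda\to|v|$. By Step 2, $\rho^*\lesssim1$. For fixed $\epsilon$, the function $e^{\ell_1^2\Delta_*}F$ equals, up to a uniform error $o(\vol(\ell_0)/\vol(\ell_1))$,
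\[
\frac{\int_MF}{r_0^{d-1}|\Sm^{d-1}|}\ \frac{e^{-(E-E_0)^2/4D\ell_1^2}}{(4\pi D\ell_1^2)^{1/2}} .
\]
By \eqref{eq:onshell}, we may set $E=|p|^2/2$ in this macroscopic function. Theorem~\ref{thm:profile} then applies at the distance $z_1=(1-O(\epsilon^2))Z$. Use $dp=|p|^{d-2}dE\,de$ and the continuity of $g$. Letting $Z\to\infty$ and then $\epsilon\to0$ in \eqref{eq:compare}, we obtain, uniformly over such bumps,
\begin{equation}\label{eq:meso}
\lambda^dr_0\,\mQ(\varrho_0F)=g(\xi,v)\int_MF+o(\vol(\ell_0))\qquad\text{in }L^2(\Pm).
\end{equation}

\emph{Step 4: the unit scale.} Now let $r_0=\lambda|v|$ and $z_0=z$. Near $(E_0,v/|v|)$, use as coordinates $\omega=E-E_0$ and the projection $q$ of $r_0e$ on $v^\perp$. In these coordinates let $F=|A(\omega,q)|^2$, and let $L_\flat$ be the generator of the compound Poisson process with jump measure $(2\pi)^{-d}S(\omega,q)\,d\omega\,dq$. By \eqref{eq:weight}, within distance $O(\ell_0^2)$ of the origin and on $\mN$,
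\[
L=r_0^{-1}L_\flat+O(\lambda^{-3/2}\ell_0^C)
\]
on functions with bounded derivatives. The Fourier multiplier of $L_\flat$ is smooth and even, and is at most $-c\min(1,|Y|^2)$ at frequency $Y$. It follows that the functions $l^d(e^{tL_\flat}F)(l\,\cdot)$, with $l^2=1+t$, are bounded in the Schwartz class for $t\ge0$.

Repeat Step 1 with the test function $\vartheta(z')\,e^{(z_0-z')L_\flat/r_0}F$ for $0\le z_0-z'\lesssim r_0\ell_0^2$, cut off at distance $\ell_0^2$. The cutoff has a negligible effect. By Step 2, the local mass is $m\lesssim\ell_0^C\lambda^{-d-1}$. The test function is $\ell_0^C$ times a symbol of type $1$. Proposition~\ref{prop:kin} and Lemma~\ref{lem:loc}(c) bound the total error by $\ell_0^CT^{-1/4}\lambda^{-d-1}$. This is $o(\lambda^{-d-1})$, because $\eta_0\ll\eta$.

Thus $\mQ(\varrho_0F)$ may be replaced by the same quantity for $e^{\ell_0^2L_\flat}F$ at the distance $z_0-r_0\ell_0^2$. The latter function has integral $\int F$. It is a sum of bumps at scale $\ell_0$, with coefficients of total size $O(1/\vol(\ell_0))$. So \eqref{eq:meso} gives
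\[
\lambda^dr_0\,\mQ(\varrho_0F)\to g(\xi,v)\int F .
\]
On the shell, $F$ and $|A(E-E_0,p-p_0)|^2$ differ by $O(\ell_0^C/\lambda)$. By \eqref{eq:local}, \eqref{eq:onshell} and Lemma~\ref{lem:loc}(b), exchanging them costs $m\lambda^{-1/2+C\eta}$. As in \eqref{eq:pointwise}, we then pass to $(u^A(z),wu^A(z))$ at a cost $m/T$. Both costs are $o(\lambda^{-d-1})$. The last assertion of the proposition follows from Lemma~\ref{lem:loc}(b) and the same bound on $m$.
\end{proof}

\subsection{Approximation by a stochastic integral}
Fix $K>0$ and a cutoff $\psi$, and put $z_*=Z-K\lambda$. The next lemma says that the field is regenerated during the last few mean free paths.

\begin{lemma}\label{lem:ito}
There is an $L^2(\Rm^d)$-valued adapted process $h(t,y)$ such that
\[
\limsup_{Z\to\infty}\rms{\psi(p)u(Z)-\textstyle\iint h(t,y)\,W(dt,dy)}\lesssim e^{-cK}.
\]
Moreover, $\E\iint\|h-h'\|^2\,dt\,dy\to0$, where $h'$ is defined for each $p_0\in\Rm^d$ by
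\begin{equation}\label{eq:integrand}
\hat h'(t,y,p_0)=-i\,1_{[z_*,Z]}(t)\,(2\pi)^{-d/2}\psi(p_0)\,e^{-(Z-t)(\Sigma(p_0)+iE_0)}\,e^{-ip_0\cdot y}\,u^A(t,y).
\end{equation}
Here $E_0=|p_0|^2/2$, and $u^A$ is as in Proposition~\ref{prop:local} with $A=\overline{\hat\varphi}$.
\end{lemma}
\begin{proof}
Let $P(s)=e^{-(Z-s)\Sigma(p)}\psi(p)$. Differentiating $P\tilde u$ gives
\[
\psi\tilde u(Z)=P(z_*)\tilde u(z_*)+\int_{z_*}^ZP(s)\big(\Sigma-i\tilde V(s)\big)\tilde u(s)\,ds .
\]
The first term is $O(e^{-cK})$. We claim that the second equals $-i\int_{z_*}^ZP(s)\tilde V(s)\tilde u(s-T)\,ds+o(1)$ in $\rms\cdot$.

Let $e_j$ be the difference of the two integrals over $[jT,(j+1)T]\cap[z_*,Z]$. It is the integral of $P[\Sigma\tilde u(s)-i\tilde V(s)(\tilde u(s)-\tilde u(s-T))]$. Replace $V$ by $V^\lambda$, and insert a wider cutoff in front of $\tilde u$. The multiplier $P$ varies by $O(T/\lambda)$ on the block. Freezing both copies of $\tilde u$ at the same point, by Lemma~\ref{lem:loc}(b) and \eqref{eq:freeze}, gives $\rms{e_j}\lesssim\lambda^{-3/4+C\eta}$.

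By \eqref{eq:memory}, $e_j$ is negligibly close to an $\mF_{(j+2)T}$-measurable vector. For the same reason, $\psi\tilde V(s)\tilde u(s-T)$ has negligible conditional mean given $\mF_{s-T/2}$. With \eqref{eq:selfenergy}, this gives $\rms{\E[e_j|\mF_{(j-2)T}]}\lesssim\lambda^{-3+C\eta}$. There are $O(\lambda)$ blocks, so \eqref{eq:sum} proves the claim.

With negligible errors, replace $\tilde u(s-T)$ by $f(s)=\E[\tilde u(s-T)|\mF_{s-T/2}]$, and cut $\varphi$ off smoothly to $|z|\le T/2$. Let $\tilde\varphi_{t,y}(s)=e^{is|p|^2/2}\varphi(s-t,x-y)e^{-is|p|^2/2}$. The stochastic Fubini theorem yields the first assertion, with
\[
h(t,y)=-ie^{-iZ|p|^2/2}\int_{z_*}^ZP(s)\,\tilde\varphi_{t,y}(s)f(s)\,ds .
\]
This is $\mF_t$-measurable, because only $s\le t+T/2$ contributes.

Replacing $P(s)$ by $P(t)$ changes $h$ by $O(1/\lambda)$ in $L^2(dy\,dx)$, so its squared cost is $O(1/\lambda)$. Next, for any $f$ we have the smoothing estimate
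\[
\int\Big\|\psi\int\tilde\varphi_{t,y}(s)f(s)\,ds\Big\|^2dy\lesssim\lambda^{-1}\int\aver{s-t}^{-4}\|f(s)\|^2ds .
\]
Indeed, after Plancherel's theorem in $y$, the left side is diagonal in the momentum $p$ of $f$. Its kernel in $(s,s')$ is the $k$-integral of $e^{i(s-s')\Omega(p,k)}\psi(p+k)^2$ against a Schwartz function of $(s-t,s'-t,k)$. Since $|\nabla_k\Omega|=|p+k|\asymp\lambda$, this kernel is $O(\aver{s-t}^{-4}\aver{s'-t}^{-4}\aver{\lambda(s-s')}^{-2})$. Schur's test gives the estimate.

We apply it to $1_{[z_*,Z]}(s)f(s)-1_{[z_*,Z]}(t)\tilde u(s)$, after inserting a wider cutoff. By Lemma~\ref{lem:loc}(b), the squared cost of this replacement is $O(\lambda^{-1+C\eta})$. Restoring the original $\varphi$ and taking the Fourier transform gives \eqref{eq:integrand}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:speckle}}
We may assume that $B$ lies in an annulus and that $\psi=1$ near $\lambda B$. Fix $K$, and let
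\[
M(v,\xi)=\lambda^{d/2}\iint\hat h(t,y,\lambda v+\xi/Z)\,W(dt,dy).
\]
This is the terminal value of a continuous martingale. By Lemma~\ref{lem:ito} and Plancherel's theorem,
\begin{equation}\label{eq:close}
\limsup_{Z\to\infty}\int_B\E|\mG_Z(v,\xi)-M(v,\xi)|^2\,dv\lesssim e^{-2cK}.
\end{equation}
Every sequence $Z\to\infty$ has a subsequence along which $\lambda^d\,\E\iint|\hat h-\hat h'|^2(t,y,\lambda v+\xi_i/Z)\,dt\,dy\to0$ for almost every $v$ and all $i$. For such $v$, the limiting brackets can be computed from \eqref{eq:integrand}. In that formula, the shift $\xi/Z$ may be dropped everywhere except in $e^{-ip_0\cdot y}$. Indeed, it changes $E_0$ by $O(\lambda^{-4})$, while $Z-t\le K\lambda$ and the local mass is $O(\ell_0^C\lambda^{-d-1})$.

\emph{Covariance.} We have $2\operatorname{Re}\Sigma(\lambda v)\sim\Sigma_0/(\lambda|v|)$ and $(2\pi)^{-d}\int_{\Rm\times v^\perp}|A|^2=\Sigma_0$. By Proposition~\ref{prop:local}, the bracket of $M(v,\xi)$ with $\overline{M(v,\xi')}$ is
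\[
\frac{\lambda^d}{(2\pi)^d}\int_{z_*}^Ze^{-2(Z-t)\operatorname{Re}\Sigma}\,\big(u^A,e^{-i(\xi-\xi')\cdot x/Z}u^A\big)\,dt+o(1)\ \longrightarrow\ \big(1-e^{-K\Sigma_0/|v|}\big)\,g(\xi-\xi',v).
\]

\emph{Circular symmetry.} The bracket of $M(v,\xi)$ with $M(v,\xi')$ pairs the wave vectors $\lambda v+k$ and $\lambda v-k$ of $u^A$, up to shifts $O(1/Z)$. Cut $[z_*,Z]$ into intervals of length about $T$. By Proposition~\ref{prop:local}, we may replace $u^A$ by a free wave on each of them. We also freeze $e^{-2(Z-t)\Sigma}$. The integrand then oscillates in $t$ with frequency $|k|^2+O(\lambda^{-4}\aver k)$. So the range $|k|\ge\epsilon$ contributes $O(T^{-1}\epsilon^{-2})$ in $L^1(\Pm)$. For $|k|\le\epsilon$, apply the Cauchy--Schwarz inequality and Proposition~\ref{prop:local}, with $A$ smoothly cut off to $|k|\le3\epsilon$. This range contributes $O(\epsilon^{d-1})+o(1)$. Since $d\ge2$, the bracket tends to zero.

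\emph{Different directions.} Suppose that $v$ and $v'$ are not parallel. The brackets of $M(v,\xi)$ with $M(v',\xi')$ and with its conjugate pair $\lambda v+k$ with $\lambda v'\mp k$. Split them smoothly into the ranges $|k\cdot v'|\le2\epsilon$ and $|k\cdot v'|\ge\epsilon$. By Proposition~\ref{prop:local}, the first range carries a fraction $O(\epsilon)+o(1)$ of the mass near $\lambda v$. The second carries a fraction $o(1)$ of the mass near $\lambda v'$. By the Cauchy--Schwarz inequality, both brackets tend to zero.

A continuous real martingale started at zero is a Brownian motion run with its bracket as clock \cite[Chapter V]{RY}. So if the terminal brackets converge in probability to a constant, the terminal values converge in law to a centered Gaussian with that variance. Apply this to real linear combinations of the variables above. For almost every $v$, the vector $(M(v,\xi_i))_i$ converges in law to $(1-e^{-K\Sigma_0/|v|})^{1/2}(\mG(v,\xi_i))_i$. For almost every pair $(v,v')$, the two vectors converge jointly to independent limits.

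Dominated convergence in $v$, and in $(v,v')$ for the variance of the integral over $B$, gives both statements of the theorem for $M$ and this limit. They hold along a subsequence of every sequence, hence as $Z\to\infty$. For Lipschitz $f$, we let $K\to\infty$ and use \eqref{eq:close}. The identity $\int\E|\mG_z(v,\xi)|^2dv=1$ provides tightness, which extends the result to bounded continuous $f$.\qed

\section{Conclusions}
A fixed smooth Gaussian medium, of any strength and any axial correlation length, turns every beam of finite energy into fully developed far-field speckle. The spectrum has width $z^{1/5}$, the speckle grains have size $1/z$, and the beam has width $z$. The single function \eqref{eq:g} describes all three. It depends on the medium only through the two numbers $D$ and $D_\perp$.

The scope of the results is limited in three ways. Gaussianity is proved for the far field, in measure with respect to the point of observation. The pointwise law of $u(z,x)$ is not determined here, and it would require a version of Proposition~\ref{prop:local} that is also localized in $x$. Our limits are limits in law, so they do not by themselves give the convergence of fourth moments such as the scintillation index. Finally, the results concern the paraxial equation itself. They apply to Helmholtz waves only as long as the angles of propagation stay small.

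\end{document}
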